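\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tU}{\widetilde{\mathcal{U}}}
\newcommand{\St}{\mathbf{St}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\Sf}{S_{\mathrm{f}}}
\newcommand{\Af}{A_{\mathrm{f}}}
\newcommand{\fWf}{{}^{\mathrm{f}}W^{\mathrm{f}}}
\newcommand{\fDf}{{}^{\mathrm{f}}\mathsf{D}^{\mathrm{f}}}
\newcommand{\Iw}{\mathrm{I}}
\newcommand{\Iwu}{\mathrm{I}_{\mathrm{u}}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\tFl}{\widetilde{\mathrm{Fl}}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\sfA}{\mathsf{A}}
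\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\scB}{\mathscr{B}}
\newcommand{\scE}{\mathscr{E}}
\newcommand{\scM}{\mathscr{M}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\scW}{\mathscr{W}}
\newcommand{\scX}{\mathscr{X}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\rmZ}{\mathrm{Z}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\SCoh}{\mathsf{SCoh}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Av}{\mathsf{Av}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\Kb}{K^{\mathrm{b}}}
\newcommand{\pH}{{}^{\mathrm{p}}\mathscr{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
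\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tp}{top}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Affine Hecke category and unipotent classes]{Modular affine Hecke category and unipotent classes in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the regular quotient of the category of monodromic \'etale perverse sheaves on the affine flag variety of a reductive group, and the free-monodromic tilting sheaves, in terms of the Langlands dual group. The group is arbitrary, and so is the characteristic $\ell \neq p$ of the coefficients. This removes all three assumptions from theorems of Bezrukavnikov--Riche. When the dual group has simply connected derived subgroup, we extend the description from the regular unipotent class to all unipotent classes, again for every $\ell$. As a consequence we obtain a Lusztig--Vogan bijection in bad characteristic.
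\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Presentation}

Let $G$ be a connected reductive group over an algebraically closed field $\F$ of characteristic $p>0$, with Borel subgroup $B=TU$. Let $\bk$ be an algebraic closure of $\F_\ell$, where $\ell \neq p$, and let $\bG \supset \bB \supset \bT$ be the Langlands dual group over $\bk$, with its negative Borel subgroup and its maximal torus.

In~\cite{br2}, building on their work with Rider~\cite{brr}, Bezrukavnikov and Riche describe the ``regular quotient'' of the affine Hecke category of $G$, and its tilting objects, by means of the regular centralizer of $\bG$. They make three assumptions:
\begin{enumerate}[label=(A\arabic*)]
\item the quotient of $X^*(T)$ by the root lattice is free, i.e.~$\bG$ has simply connected derived subgroup;
\item the quotient of $X_*(T)$ by the coroot lattice has no $\ell$-torsion, i.e.~the center of $\bG$ is smooth;
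\item $\ell$ exceeds a bound depending on the root system (e.g.~$n$ in type $\mathbf{B}_n$ and $31$ in type $\mathbf{E}_8$), which forces $\ell$ to be good.
\end{enumerate}
They expect that (A3) can be relaxed at least to the condition that $\ell$ is good.

The present paper improves on these results in two ways. First, we prove them for all $G$ and all $\ell$, bad primes included. The statements are unchanged as long as (A1) holds; without (A1) they have to be modified. Second, under (A1) we show that the description of the regular quotient is the restriction to the open class of an equivalence involving all the unipotent classes of $\bG$.

\subsection{Categories of perverse sheaves}

We follow the notation of~\cite{br2}. Let $\Iw$ be the Iwahori subgroup of the loop group $\mathrm{L}G$ determined by $B$, and $\Iwu$ its pro-unipotent radical. Set $\Fl_G=\mathrm{L}G/\Iw$ and $\tFl_G=\mathrm{L}G/\Iwu$. Let $\sfP_{\Iw,\Iw}$ be the category of $\Iw$-equivariant \'etale perverse $\bk$-sheaves on $\Fl_G$. The pullbacks of its objects generate a triangulated subcategory $\sfD_{\Iwu,\Iwu}$ of the $\Iwu$-equivariant derived category of $\tFl_G$, with perverse heart $\sfP_{\Iwu,\Iwu}$. The simple objects $L_w$ of this heart are labeled by the extended affine Weyl group $W=\Wf \ltimes X_*(T)$.

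Let $\Omega \subset W$ be the subgroup of elements of length $0$. The \emph{regular quotients} $\sfP^0_{\Iw,\Iw}$ and $\sfP^0_{\Iwu,\Iwu}$ are the Serre quotients obtained by killing the simple objects whose label is not in $\Omega$. Convolution makes them monoidal (without unit in the second case). The geometric Satake equivalence and Gaitsgory's nearby cycles construction~\cite{ga} give a monoidal functor $\sZ^0 : \Rep(\bG) \to \sfP^0_{\Iw,\Iw}$, which carries a monodromy automorphism.

\subsection{The regular quotients}

Let $\tG=\bG \times^{\bB} \bB$ be the multiplicative Grothendieck resolution, $\tU \subset \tG$ the Springer resolution, and $\St=\tG \times_{\bG} \tG$ the Steinberg variety. A subscript ``$\reg$'' denotes the part lying over the regular elements of $\bG$. We write $\Coh^{\bG}_0$ for equivariant coherent sheaves whose set-theoretic support lies over the unipotent variety $\cU$.

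\begin{thm}
\label{thm:intro-1}
For any $G$ and any $\ell \neq p$, there is an equivalence of abelian monoidal categories
\[
\Phi_{\Iwu,\Iwu} : \sfP^0_{\Iwu,\Iwu} \simto \Coh_0^{\bG}(\St_\reg).
\]
It restricts to an equivalence $\sfP^0_{\Iw,\Iw} \simto \Coh^{\bG}(\tU_\reg \times_{\bG} \tU_\reg)$. The latter sends $\sZ^0(V)$ to the sheaf $V \otimes \scO_{\tU_\reg}$ on the diagonal, and monodromy to the tautological automorphism.
\end{thm}

\subsection{Description of tilting perverse sheaves}

Let $\sfT^\wedge_{\Iwu,\Iwu}$ be the monoidal category of free-monodromic tilting perverse sheaves on $\tFl_G$. Let $\St^\wedge_\reg$ be the base change of $\St_\reg$ to the completed local ring of $\bT/\Wf$ at the image of $e$. In \S\ref{ss:soergel-sheaves} we define explicit sheaves $\scM_\omega$ ($\omega \in \Omega$) and $\scB_s$ ($s$ a simple reflection of $W$) on this scheme. They generate, under convolution, direct sums and direct summands, a category $\SCoh^{\bG}(\St^\wedge_\reg)$.

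\begin{thm}
\label{thm:intro-2}
For any $G$ and any $\ell \neq p$, there is an equivalence of monoidal categories $\sfT^\wedge_{\Iwu,\Iwu} \simto \SCoh^{\bG}(\St^\wedge_\reg)$.
\end{thm}

To compare with~\cite{br2}, fix a regular unipotent element $\su \in \bB$. Under (A1), let $\mathbb{I}_\Sigma$ be the pullback to $\bT \times_{\bT/\Wf} \bT$ of the universal centralizer over a Steinberg section $\Sigma$. Centralizers are scheme-theoretic, and need not be smooth here.

\begin{cor}
\label{cor:intro}
Let $\ell \neq p$ be any prime.
\begin{enumerate}
\item
If \textup{(A1)} holds, there are compatible monoidal equivalences
\[
\sfP^0_{\Iw,\Iw} \cong \Rep(\rmZ_{\bG}(\su)), \quad \sfP^0_{\Iwu,\Iwu} \cong \Rep_0(\mathbb{I}_\Sigma), \quad \sfT^\wedge_{\Iwu,\Iwu} \cong \mathsf{SRep}(\mathbb{I}^\wedge_\Sigma),
\]
with right-hand sides defined as in~\cite[\S 1]{br2}. That is, Theorems~1.1, 1.3 and~1.5 of~\cite{br2} hold without \textup{(A2)} and \textup{(A3)}.
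\item
For arbitrary $G$, there is a monoidal equivalence $\sfP^0_{\Iw,\Iw} \cong \Rep(\rmZ_{\bG}(\su))$ identifying $\sZ^0$ with restriction if and only if the quotient of $X^*(T)$ by the root lattice has no $\ell$-torsion.
\end{enumerate}
\end{cor}

\subsection{The other unipotent classes}

Let $\fWf \subset W$ be the set of elements $w$ which are minimal in $\Wf w \Wf$. It contains $\Omega$, and is in bijection with the set of dominant weights of $\bG$. Let $\fDf$ be the Verdier quotient of $\sfD_{\Iwu,\Iwu}$ by the subcategory generated by the $L_w$ with $w \notin \fWf$. It inherits a perverse t-structure, and $\sfP^0_{\Iwu,\Iwu}$ is a quotient of its heart. On the dual side, under (A1), $\St_\reg$ is an open subscheme of the affine scheme
\[
\bY = \bG \times_{\bT/\Wf} (\bT \times_{\bT/\Wf} \bT).
\]

\begin{thm}
\label{thm:intro-3}
Assume \textup{(A1)}, and let $\ell \neq p$ be any prime. There is an equivalence of triangulated categories
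\[
\Psi : \fDf \simto \Db\Coh_0^{\bG}(\bY)
\]
which identifies the perverse t-structure with the perverse coherent t-structure of middle perversity. For perverse $M$ we have $\Psi(M)_{|\St_\reg} \cong \Phi_{\Iwu,\Iwu}(M)$.
\end{thm}

\begin{cor}
\label{cor:LV}
Let $\bG$ be a connected reductive group over $\bk$ with simply connected derived subgroup, in any characteristic $\ell$. Then $\Psi$ induces a bijection between the dominant weights of $\bG$ and the conjugacy classes of pairs $(u,E)$, where $u \in \bG$ is unipotent and $E$ is a simple $\rmZ_{\bG}(u)$-module.
\end{cor}

\begin{rmk}
In bad characteristic $\bG$ may have more unipotent classes than the complex group of the same type; for $\mathbf{G}_2$ and $\ell=3$ there are six instead of five. The partition of $\fWf$ given by Corollary~\ref{cor:LV} then has more parts than the partition by two-sided Kazhdan--Lusztig cells.
\end{rmk}

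\subsection{Relation with other work}

For coefficients of characteristic $0$, the prototypes of these results are due to Arkhipov--Bezrukavnikov~\cite{ab} and Bezrukavnikov~\cite{be-nilp,be}. In particular Theorem~\ref{thm:intro-3} is modeled on~\cite{be-nilp}, from which we borrow the idea of testing t-exactness on direct images of line bundles on the Springer resolution. For $\ell$ larger than (roughly) the Coxeter number, the whole affine Hecke category and its t-structure are described in~\cite{br3}. The Lusztig--Vogan bijection was constructed in~\cite{be-qe} in characteristic $0$, and in~\cite{ac,ahr} in good characteristic, for the nilpotent cone.

The closest recent work is that of Dhillon--Taylor~\cite{dt1,dt2}. For \emph{complex} groups and sheaves in the analytic topology, they prove with integer coefficients that the universal monodromic affine Hecke category is equivalent to ind-coherent sheaves on $\St/\bG$, and that the bi-Whittaker category is equivalent to ind-perfect complexes on $\bG/\bG$. The complex analogues of Theorems~\ref{thm:intro-1} and~\ref{thm:intro-2} can presumably be extracted from their equivalence. Our results concern \'etale sheaves in characteristic $p$, and the proofs are independent of theirs. To our knowledge, the identification of t-structures in Theorem~\ref{thm:intro-3} and Corollary~\ref{cor:LV} are new for bad primes in either setting.

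Proposition~\ref{prop:tilting} below, the tilting property of central sheaves, was proved in~\cite{brr} under (A3). Taylor~\cite{ta} proved it for complex groups and integer coefficients by global and microlocal methods; we give a local proof. Dhillon--Li--Yun--Zhu~\cite{dlyz} describe monodromic affine Hecke categories with mod $\ell$ coefficients by Soergel bimodules. Finally, Corollary~\ref{cor:intro}(2) uses a theorem of Cotner~\cite{co}.

\subsection{Contents}

In~\cite{brr,br2} the tilting property is proved first, then the equivariant theorem, which is finally deformed. We proceed in the opposite order.

Section~\ref{sec:coh} contains preliminaries on the dual side. In Section~\ref{sec:perv} we show that a completed version of the regular quotient is a category of modules over a commutative algebra $A$. The key point (Proposition~\ref{prop:stabilizer}) is that $A$ is the full stabilizer of the ``Bott--Samelson lattices.'' This follows Soergel's method in the geometric form of~\cite{by,br1}, with generic decompositions as in~\cite{abe}. In Section~\ref{sec:equiv} we use central sheaves to build an exact faithful functor from coherent sheaves to $A$-modules, and Proposition~\ref{prop:stabilizer} forces it to be an equivalence. Section~\ref{sec:tilting} deduces the tilting property, and Section~\ref{sec:pcoh} proves Theorem~\ref{thm:intro-3}.

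\subsection{Notation and conventions}
\label{ss:notation}

From now on, ``roots'' and ``weights'' are those of $(\bG,\bT)$. We set $r=\dim \bT$, and write $\Sf \subset S$ for the simple reflections of $\Wf$ and $W$. For a weight $\lambda$, we denote by $\st(\lambda) \in W$ the translation and by $e^\lambda$ the function on $\bT$ attached to it.

Let $(R,\fm)$ and $(R_0,\fm_0)$ be the completed local rings of $\bT$ and $\bT/\Wf$ at $e$ and its image, and let $Q=\mathrm{Frac}(R)$. For a scheme $Y$ over $\bT/\Wf$ we denote by $Y^\wedge$ its base change to $R_0$; thus $\bT^\wedge=\Spec(R)$. An object of an $R$-linear abelian category is \emph{torsion-free} if every nonzero element of $R$ acts on it injectively.

We will use the following elementary \emph{extension principle}. Let $\mathsf{F}$ be a full additive subcategory of an abelian category, such that every object is a quotient of an object of $\mathsf{F}$. Then a morphism between the restrictions to $\mathsf{F}$ of two right exact functors extends uniquely to the whole category.

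\section{Coherent sheaves on the Steinberg variety}
\label{sec:coh}

\subsection{The regular locus}
\label{ss:reg-locus}

Let $\nu : \tG \to \bG$ and $\eta : \tG \to \bT$ be the natural maps, so that $\tU=\eta^{-1}(e)$. Fix an embedding of $G$ in a group $G'$ which has the same derived subgroup and satisfies (A1), e.g.~$G'=(G \times T)/\rmZ(G)$. Dually we have a surjection $\bG' \to \bG$ whose kernel is a central torus $\mathbf{C}$.

By~\cite[\S\S 2.1, 2.3, 2.7]{br2}, $\scO(\bT')$ is free over $\scO(\bT'/\Wf)$, the geometric fibers of $\bG'_\reg \to \bT'/\Wf$ are conjugacy classes, and $\tG'_\reg=\bG'_\reg \times_{\bT'/\Wf} \bT'$. Dividing by the translation action of $\mathbf{C}$ we obtain the following properties.
\begin{enumerate}[label=(\alph*)]
\item
The map $\nu$ is finite and flat over $\bG_\reg$. The map $\eta$ is smooth, and the geometric fibers of its restriction to $\tG_\reg$ are $\bG$-orbits.
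\item
The scheme $\bX=(\bT' \times_{\bT'/\Wf} \bT')/\mathbf{C}$ is a finite flat groupoid over $\bT$. There is a $\bG$-invariant morphism of groupoids $\kappa : \St_\reg \to \bX$ which identifies $\St_\reg$ with $\tG_\reg \times_{\bT} \bX$, for either projection. (Such a groupoid is also used in~\cite[\S 2]{dt2}.)
\item
Over the generic point of $\bT/\Wf$, the scheme $\bX$ is the disjoint union of the graphs $\{(w(t),t)\}$ for $w \in \Wf$. There we also have $\tG=\bG \times_{\bT/\Wf} \bT \cong \bG/\bT \times \bT$ and $\St=\bG \times_{\bT/\Wf} \bX$.
\end{enumerate}
The complement of $\bG_\reg$ in $\bG$ has codimension at least $3$, see~\cite[\S 4.13]{hu}. The complement of $\tG_\reg$ in $\tG$ has codimension at least $2$, since it misses the generic fiber of $\eta$ and is nowhere dense in every fiber.

We set
\[
\sfK=\Coh^{\bG}(\bG^\wedge_\reg), \qquad \sfB=\Coh^{\bG}(\St^\wedge_\reg), \qquad \scE=\nu_*\scO_{\tG^\wedge_\reg} \in \sfK,
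\]
and denote by $\pi : \St^\wedge_\reg \to \bG^\wedge_\reg$ the projection. Objects of $\sfB$ are $\scE$-bimodules in $\sfK$. Convolution is the right exact product $\circledast=\otimes_{\scE}$, whose unit is the structure sheaf $\scO_\Delta$ of the diagonal. We regard $\sfB$ as $R$-linear through the second factor. Since $\pi_*\scO=\scE \otimes \scE$, for $M$ in $\sfB$ we have
\begin{equation}
\label{eqn:OMO}
\scO \circledast M \circledast \scO \cong \pi^*\pi_* M.
\end{equation}
Sheaves of the form $V \otimes \scO$ with $V \in \Rep(\bG)$ will be called \emph{free}.

\begin{lem}
\phantomsection
\label{lem:coh}
\begin{enumerate}
\item
\label{it:coh-1}
Every object of $\sfK$ or $\sfB$ is a quotient of a free one. Free sheaves have the same morphisms on $\bG^\wedge_\reg$ and on $\bG^\wedge$.
\item
\label{it:coh-2}
A nonzero object of $\sfK$ has a nonzero fiber at $\su$.
\item
\label{it:coh-3}
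The category $\sfB \otimes_R Q$ is semisimple. In it, $\Hom(V \otimes \scO,V' \otimes \scO)$ has dimension $\#\Wf \cdot \dim \Hom_{\bT}(V,V')$.
\item
\label{it:coh-4}
Any morphism of free sheaves on $\bG$, precomposed with a suitable surjection of $\bG$-modules, is a composition of morphisms of $\bG$-modules and a map $\id \otimes \sm_E^{\mathrm{taut}}$. Here $\sm_E^{\mathrm{taut}}$ is the tautological automorphism of $E \otimes \scO$, for some $E \in \Rep(\bG)$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim~\eqref{it:coh-1} follows from quasi-affineness, the codimension estimate and flat base change. For~\eqref{it:coh-2}, pull back to $\tG^\wedge_\reg$. By (a), the support is then the preimage of a nonempty closed subset of $\Spec(R)$, which contains the closed point. Claim~\eqref{it:coh-3} follows from (c).

For~\eqref{it:coh-4}, view the morphism as a map $V \to V' \otimes \scO(\bG)$. It lands in the image of the matrix coefficient map $V' \otimes E^* \otimes E \to V' \otimes \scO(\bG)$ for some $E$. The fiber product of these two maps surjects onto $V$ and has the required property.
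\end{proof}

\subsection{Soergel sheaves}
\label{ss:soergel-sheaves}

Restriction to the graphs in (c) embeds $\scO(\bX^\wedge)$ in the product $R^{\Wf}$ of copies of $R$ indexed by $\Wf$. (In this paper such exponents never denote invariants.) For $x \in \Wf$, let $R_x$ be the quotient of $\scO(\bX^\wedge)$ given by the $x$-coordinate. For a root $\beta$, the quotient given by the coordinates $e$ and $s_\beta$ is
\[
N_\beta=\{(f,g) \in R \times R \mid f \equiv g \bmod (1-e^\beta)\}.
\]
Indeed this can be checked after the faithfully flat base change from $\bT$ to $\bT'$. There the quotient is spanned by the pairs $(e^\lambda,e^{s_\beta\lambda})$, and $\langle \lambda,\beta^\vee \rangle$ takes the value $1$.

By (b), pullback $\kappa^*$ is an exact, faithful and monoidal functor from finitely generated $\scO(\bX^\wedge)$-modules, with the product $\otimes_R$ of bimodules, to $\sfB$. For $w=\st(\lambda)x$ with $x \in \Wf$ we set
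\[
\scM_w=\scO_\Delta(\lambda) \circledast \kappa^*R_x.
\]
Let $s=\st(n\beta)s_\beta \in S$, and choose $\lambda \in X^*(\bT')$ with $\langle \lambda,\beta^\vee \rangle=n$ (take $\lambda=0$ if $n=0$). The line bundle $\scO(\lambda,-\lambda)$ on $\bG/\bB \times \bG/\bB$ is $\bG$-equivariant, because $\mathbf{C}$ acts trivially on it. Pulling it back to $\St^\wedge_\reg$, we set
\[
\scB_s=\scO(\lambda,-\lambda) \otimes \kappa^*N_\beta.
\]
This sheaf is flat over $R$. Since $\lambda-s_\beta\lambda=n\beta$, it is isomorphic to $\scM_e \oplus \scM_s$ in $\sfB \otimes_R Q$. (Lemma~\ref{lem:images} and Theorem~\ref{thm:main} will show that it does not depend on $\lambda$.)

\subsection{Cohomology vanishing}

The next lemma is used only in Sections~\ref{sec:tilting} and~\ref{sec:pcoh}. The groups act on their coordinate rings by conjugation.

\begin{lem}
\label{lem:vanishing}
Assume \textup{(A1)}. If $V \in \Rep(\bG)$ has a good filtration, $\lambda$ is dominant and $i>0$, then
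\[
\mathsf{H}^i(\bG,V \otimes \scO(\bG))=0, \qquad \mathsf{H}^i(\bB,V \otimes \bk_{\bB}(\lambda) \otimes \scO(\bB))=0.
\]
\end{lem}

\begin{proof}
The module $V \otimes \scO(\bG)$ has a good filtration by~\cite[\S\S II.4.20--4.21]{ja}, which gives the first claim.

For the second, $\bB$ is a quotient of $(\bB \cap \mathscr{D}\bG) \times \mathbf{Z}$, with $\mathbf{Z}$ a torus, by a finite central diagonalizable group. Thus $\scO(\bB)$ is a direct summand of the coordinate ring of this product, and we may assume that $\bG$ is semisimple and simply connected. Let $P(\mu)$ and $Q(\mu)$ be the dual Joseph modules and the minimal relative Schubert modules. The claim follows from three facts, valid in all characteristics:
\begin{itemize}
\item $\scO(\bB)$ has a filtration with subquotients $P(\mu) \otimes Q(-\mu)$, see~\cite[Theorem~1.13]{vdk1} or~\cite[Theorem~11]{bp};
\item $V \otimes \bk_{\bB}(\lambda) \otimes P(\mu)$ has a filtration by dual Joseph modules, by Mathieu's theorems, see~\cite[Chap.~6]{vdk2};
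\item $\mathsf{H}^i(\bB,P(\mu) \otimes Q(\mu'))=0$ for all $\mu,\mu'$ and $i>0$, see~\cite[Chap.~3]{vdk2}.\qedhere
\end{itemize}
\end{proof}

\section{Free-monodromic perverse sheaves}
\label{sec:perv}

\subsection{Reminder}

Let $\sfD^\wedge \supset \sfP^\wedge \supset \sfT^\wedge$ be Yun's completion of $\sfD_{\Iwu,\Iwu}$, its perverse heart, and its tilting objects. We write $\star$ for convolution. We omit the superscript $\wedge$ on objects: $\Delta_w$, $\nabla_w$, $\scT_w$, $\scW_\lambda$ and $\sZ(V)$ are the \emph{free-monodromic} standard, costandard, indecomposable tilting, Wakimoto and central sheaves, and $\delta=\Delta_e$ is the unit. The following facts hold for any $G$ and $\ell$; see~\cite[\S\S 4--7 and Appendix~C]{br2}, which builds on~\cite{by,br1,be}.

\begin{enumerate}[label=(R\arabic*)]
\item
The category $\sfD^\wedge$ is Krull--Schmidt. Its t-structure is bounded and glued from the strata $\tFl_{G,w}$, each of which contributes the bounded derived category of finitely generated $R$-modules. Every object has a left and a right monodromy action of $R$, commuting with all morphisms. On perverse sheaves they agree on $R_0$, and on $M \star N$ the right action on $M$ agrees with the left action on $N$. We use the right action as the $R$-linear structure; morphism spaces are then finitely generated. The category $\sfP_{\Iwu,\Iwu}$ consists of the objects of $\sfP^\wedge$ killed by a power of $\fm$, and $\sfP_{\Iw,\Iw}$ of those killed by $\fm$ on both sides.
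\item
The objects $\Delta_w$ and $\nabla_w$ are perverse and flat over $R$, and the $\Delta_w[i]$ with $i \geq 0$ generate the nonpositive part of the t-structure under extensions. We have $\End(\Delta_w)=R$, and $\Hom(\Delta_w,\Delta_y)=0$ if $w \neq y$. The reductions $\overline\Delta_w$ and $\overline\nabla_w$ modulo $\fm$ are the pullbacks of the usual standard and costandard objects on $\Fl_G$. Each has exactly one composition factor with label in $\Omega$, which for $\overline\nabla_w$ is its head~\cite[Lemma~4.5]{brr}.
\item
We have $\Delta_w \star \Delta_y \cong \Delta_{wy}$ and $\nabla_w \star \nabla_y \cong \nabla_{wy}$ when lengths add, and $\Delta_w$ is inverse to $\nabla_{w^{-1}}$. For any $M$ and $w$, the object $M \star L_w$ lies in $\sfD_{\Iwu,\Iwu}$. If $w \notin \Omega$, its perverse cohomology has no composition factor with label in $\Omega$. The subcategory $\sfT^\wedge$ is monoidal, and convolution with its objects is t-exact on both sides. There are equivalences $\Kb\sfT^\wedge \cong \Db\sfP^\wedge \cong \sfD^\wedge$, whose composition is monoidal.
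\item
The functor $\sZ : \Rep(\bG) \to \sfP^\wedge$ is exact, monoidal and central, and $\sZ(V) \star (-)$ is t-exact. It has a monodromy automorphism $\sm$ compatible with these structures, and it reduces to Gaitsgory's functor modulo $\fm$. The object $\sZ(V)$ has a filtration in which $\scW_\lambda$ occurs $\dim V_\lambda$ times, and $\sm$ acts on these subquotients by $e^\lambda$. We have $\scW_\lambda \star \scW_\mu \cong \scW_{\lambda+\mu}$, $\scW_\lambda \cong \nabla_{\st(\lambda)}$ for $\lambda$ dominant, and $\Hom(\scW_\lambda,\scW_\mu[i])=0$ unless $\mu \preceq \lambda$.
\item
The functor $\sZ$ extends to an $R_0$-linear monoidal functor on free sheaves on $\bG^\wedge$, sending $\sm^{\mathrm{taut}}$ to $\sm$. The centrality isomorphisms are natural for this extension. (These are the first two lemmas of~\cite[\S 10.3]{br2}. Their proofs use only (R4) and the trace formula of~\cite[\S 7.6]{br2}, and none of (A1)--(A3).)
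\item
The object $\Xi=\scT_{w_\circ}$, with $w_\circ$ the longest element of $\Wf$, is the projective cover of $L_e$ among perverse sheaves supported on $G/U$. It is its own dual for $\star$. On such sheaves $\Xi \star (-)$ is the comonad defined by Whittaker averaging and its left adjoint, both of which commute with convolution on the right.
\end{enumerate}

\subsection{Projective objects}
\label{ss:projectives}

Enumerate $W=\{w_1,w_2,\dots\}$ so that each $W_n=\{w_1,\dots,w_n\}$ is a lower set for the Bruhat order, and so that $\Wf$ is one of the $W_n$. Let $\sfP^\wedge_n$ be the category of perverse sheaves supported on the strata labeled by $W_n$. The next lemma adapts the construction of~\cite[\S 3.2]{bgs}.

\begin{lem}
\label{lem:proj}
There are objects $P_n \in \sfP^\wedge_n$, with $P_0=0$, and exact sequences
\[
0 \to \Delta_{w_n} \xrightarrow{\iota} P_n \to P_{n-1} \to 0,
\]
such that $\Hom(P_n,M[i])=0$ for $M \in \sfP^\wedge_n$ and $i \neq 0$. For $w \in W_n$, the space $\Hom(P_n,L_w)$ is $\bk$ if $w \in \Omega$, and $0$ otherwise.
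\end{lem}

\begin{proof}
Let $w=w_n$. If $w \in \Omega$, the earlier strata lie in other connected components, and we take $P_n=P_{n-1} \oplus \Delta_w$.

Assume that $w \notin \Omega$. The cone $C$ of $\Delta_w \to \nabla_w$ lies in nonpositive degrees and is supported on $W_{n-1}$. Hence $\Hom(P_{n-1},\Delta_w[i])=\Hom(P_{n-1},C[i-1])$ vanishes for $i \geq 2$. Choose a minimal system of generators $\epsilon_1,\dots,\epsilon_d$ of the $R$-module $\Ext^1(P_{n-1},\Delta_w)$, and let $P_n$ be the corresponding extension of $P_{n-1}$ by $\Delta_w^{\oplus d}$. Then $\Hom(P_n,\Delta_w[i])=0$ for $i>0$. Moreover $\Hom(P_n,M[i])=\Hom(P_{n-1},M[i])$ if $M$ is supported on $W_{n-1}$. By (R2), the vanishing claim follows.

A morphism $f : P_n \to L_w$ lifts to $P_n \to \Delta_w$. The restriction $(c_1,\dots,c_d)$ of the lift to $\Delta_w^{\oplus d}$ satisfies $\sum c_j\epsilon_j=0$, so that each $c_j$ lies in $\fm$. Hence $f$ factors through $P_{n-1}$, and is zero. Finally $d=\dim\Hom(P_n,\overline\nabla_w)$, which is $1$ by (R2).
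\end{proof}

Set $A_n=\End(P_n)$. There are no nonzero morphisms between distinct standard objects. Hence $a \in A_n$ preserves the standard filtration of $P_n$, acts on each $\Delta_w$ by a scalar $a_w \in R$, and is determined by these scalars. So $A_n$ is a subalgebra of $R^{W_n}$, and $A_n \to A_{n-1}$ is surjective by projectivity. Let $A=\varprojlim A_n$, and let $\sfA$ be the category of $A$-modules which are finitely generated modules over some $A_n$. The functor
\[
\V : \sfP^\wedge \to \sfA, \qquad \V M=\Hom(P_n,M) \quad (n \gg 0)
\]
is exact. On $\sfP^\wedge_n$ it has the fully faithful left adjoint $P_n \otimes_{A_n} (-)$, so it identifies $\sfA$ with the Serre quotient $\sfP^\wedge/\ker\V$. By (R1), $\sfP^0_{\Iwu,\Iwu}$ is the subcategory of objects of $\sfA$ killed by a power of $\fm$, and $\sfP^0_{\Iw,\Iw}$ that of objects killed by $\fm$ on both sides.

Let $R_w$ be the module $R$ on which $a$ acts by $a_w$. For $w=w_n$, restriction along $\iota$ identifies $\V\nabla_w$ with $\Hom(\Delta_w,\nabla_w)$, and embeds $\V\Delta_w$ in $\End(\Delta_w)$. The module $\V\Delta_w$ is nonzero and cyclic, since $\V\overline\Delta_w=\bk$. Hence
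\begin{equation}
\label{eqn:V-standard}
\V\Delta_w \cong R_w \cong \V\nabla_w,
\end{equation}
and $\V$ sends nonzero morphisms $\Delta_w \to \nabla_w$ to nonzero morphisms. In particular $A_n$ is $R$-free of rank $n$, so that $A_n \otimes_R Q=Q^{W_n}$. Every $M$ in $\sfA$ therefore has a decomposition $M \otimes_R Q=\bigoplus_w M^w$. We call \emph{labels} of $M$ the elements $w$ with $M^w \neq 0$.

\begin{lem}
\label{lem:ff}
Let $M,N \in \sfP^\wedge$. Assume that $N$ is torsion-free, and that $\Hom(M,L_y)=0$ for all $y \notin \Omega$. Then $\Hom(M,N) \simto \Hom(\V M,\V N)$. If $M$ is also torsion-free, then $\Ext^1(M,N) \to \Ext^1(\V M,\V N)$ is injective. In particular, $\V$ is fully faithful on $\sfT^\wedge$.
\end{lem}

\begin{proof}
For the first claim it suffices to see that $M$ has no nonzero quotient, and $N$ no nonzero subobject, in $\ker\V$. A nonzero perverse sheaf has a nonzero reduction modulo $\fm$, as one sees on a stratum open in its support. If it lies in $\ker\V$, it therefore surjects onto some $L_y$ with $y \notin \Omega$. This settles the case of $M$.

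Let $N' \subset N$ be nonzero, and let $w$ label a stratum open in its support. The restriction of $N'$ to this stratum is a nonzero torsion-free $R$-module. Hence some nonzero morphism $\Delta_w \to \nabla_w$ factors through $N'$, and $\V N' \neq 0$.

If $M$ is torsion-free, so is any extension $E$ of $M$ by $N$. A splitting $\V M \to \V E$ then comes from a splitting of $E$, by the first claim. Finally, tilting objects satisfy all these conditions by (R2).
\end{proof}

\subsection{The monoidal structure}
\label{ss:monoidal}

For $M \in \sfD^\wedge$, let $\tp(M)$ be the largest $i$ such that $\V\pH^i(M) \neq 0$, or $-\infty$ if there is none.

\begin{lem}
We have $\tp(M \star N) \leq \tp(M)+\tp(N)$.
\end{lem}

\begin{proof}
The object $L_e$ is the quotient of $\delta$ by a regular system of parameters of $R$. So $M \star L_e$ is obtained from $M$ by taking $r$ successive cones of elements of $\fm$, and Nakayama's lemma gives $\tp(M \star L_e)=\tp(M)$. We may therefore replace $N$ by $N \star L_e \in \sfD_{\Iwu,\Iwu}$, and then assume by d\'evissage that $N=L_w$. If $w \notin \Omega$, both sides are $-\infty$ by (R3). If $w \in \Omega$, then $L_w=L_e \star \Delta_w$, and $(-) \star \Delta_w$ preserves $\tp$.
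\end{proof}

Thus the objects with $\tp=-\infty$ form a two-sided ideal. The quotient of $\sfD^\wedge$ by this ideal has a t-structure with heart $\sfA$, see~\cite[Appendix~A]{br2}, and convolution is right t-exact for it. So
\[
\V M \star \V N := \V\pH^0(M \star N)
\]
defines a right exact monoidal product on $\sfA$. It extends the products of $\sfP^0_{\Iwu,\Iwu}$ and $\sfP^0_{\Iw,\Iw}$, see~\cite[\S\S 5.2--5.3]{br2}.

By (R3) and~\eqref{eqn:V-standard} we have $R_w \star R_y \cong R_{wy}$ for all $w,y$, and $\V\scW_\lambda \cong R_{\st(\lambda)}$. The product with $\V\sZ(V)$, or with the image of a tilting object, is exact. The product with $\V\Xi$ on either side is also faithful, because $\Xi$ surjects onto $\delta$.

\subsection{Bott--Samelson lattices}

Let $s=\st(n\beta)s_\beta \in S$. We will say that $M \in \sfA$ is \emph{of type $s$} if the following conditions hold:
\begin{itemize}
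\item $M$ is $R$-free of rank $2$, with labels $e$ and $s$;
\item the endomorphism $\varphi$ of $M \otimes_R Q$ which acts by $1-e^\beta$ on $M^e$ and by $0$ on $M^s$ preserves $M$, and is nonzero on $M/\fm M$.
\end{itemize}
By Nakayama's lemma, such an $M$ is free of rank one over $R[\varphi]=N_\beta$. It is therefore unique up to isomorphism.

\begin{lem}
\label{lem:Ts}
The object $\V\scT_s$ is of type $s$.
\end{lem}

\begin{proof}
There are exact sequences $\Delta_s \hookrightarrow \scT_s \twoheadrightarrow \delta$ and $\delta \hookrightarrow \scT_s \twoheadrightarrow \nabla_s$, whose images under $\V$ split over $R$. So the image under $\V$ of the composition $\scT_s \to \delta \to \scT_s$ is nonzero modulo $\fm$. It acts by $0$ on the $s$-component, and on the $e$-component by the scalar $c$ given by $\delta \to \scT_s \to \delta$.

The cokernel of $c$ is the cokernel of $\Delta_s \to \nabla_s$. Now $\tFl_{G,e}$ is a smooth divisor in the smooth closure of $\tFl_{G,s}$. The monodromy around it of the free-monodromic local system on $\tFl_{G,s}$ is $e^{\pm\beta}$, as one sees on $\mathrm{SL}_2/U=\mathbb{A}^2 \smallsetminus \{0\}$. Hence this cokernel is $\delta/(1-e^\beta)\delta$, and $c$ is a unit multiple of $1-e^\beta$.
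\end{proof}

For each $w \in W$ choose a reduced expression $w=\omega s_1 \cdots s_k$, and set $\scT_{\underline w}=\scT_\omega \star \scT_{s_1} \star \cdots \star \scT_{s_k}$. Let $\Lambda_n=\bigoplus_{w \in W_n} \V\scT_{\underline w}$. This is an $A_n$-module which is free over $R$.

\begin{prop}
\label{prop:stabilizer}
An element $a \in Q^{W_n}$ preserves the lattice $\Lambda_n \subset \Lambda_n \otimes_R Q$ if and only if it belongs to $A_n$.
\end{prop}

\begin{proof}
Assume that $a$ preserves $\Lambda_n$, and let $w=w_n$. By induction the image of $a$ in $Q^{W_{n-1}}$ lies in $A_{n-1}$. Subtracting an element of $A_n$, we may assume that $a_y=0$ for $y \neq w$.

There are morphisms $i : \Delta_w \hookrightarrow \scT_{\underline w}$ and $j : \scT_{\underline w} \twoheadrightarrow \nabla_w$ which are isomorphisms over $\tFl_{G,w}$. The module $\V(\mathrm{coker}\, i)$ is torsion-free and does not have the label $w$. Hence $a$ maps $\V\scT_{\underline w}$ into $\V\Delta_w$.

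Let $q : P_n \to \nabla_w$ be the morphism with $q\iota=ji$, and write $q=jv$ with $v \in \V\scT_{\underline w}$. Then $a \cdot v=if$ for some $f : P_n \to \Delta_w$. Composing with $j$ we find $a_wq=jif$, and restricting along $\iota$ we find $f\iota=a_w$. So the endomorphism $\iota f$ of $P_n$ has coordinate $a_w$ at $w$, and $0$ elsewhere. It equals $a$.
\end{proof}

\subsection{The case of \texorpdfstring{$G/U$}{G/U}}

When $W_n=\Wf$ we have $P_n \cong \Xi$ by (R6). We then write $\Af$ for the local ring $A_n$, and $\sfA_{\mathrm f} \subset \sfA$ for the monoidal subcategory of $\Af$-modules. Left and right monodromy make each of its objects an $R$-bimodule; on $R_w$, the left action of $f$ is the right action of $w^{-1}(f)$. Under (A1), the following lemma is due to Bezrukavnikov--Riche~\cite{br1}; see~\cite[\S 8]{br2}.

\begin{lem}
\label{lem:finite}
The forgetful functor from $\sfA_{\mathrm f}$ to $R$-bimodules is monoidal, and $\Af=\scO(\bX^\wedge)$ as subalgebras of $R^{\Wf}$.
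\end{lem}

\begin{proof}
By (R6), $\Xi$ is a coalgebra. This gives a lax monoidal structure on $\Hom(\Xi,-)$, that is, associative and unital maps $M \otimes_R N \to M \star N$ for $M,N \in \sfA_{\mathrm f}$. They are bijective for $N=R_e$, hence for $N=\bk$ by right exactness. If $M=\V\Xi$, both sides are exact in $N$. The map is then bijective for $N$ of finite length, and for all $N$ by reduction modulo the powers of $\fm$. The case of any $M$ follows by right exactness.

By Proposition~\ref{prop:stabilizer} and Lemma~\ref{lem:Ts}, $\Af$ is the stabilizer in $R^{\Wf}$ of finitely many lattices $N_{\alpha_1} \otimes_R \cdots \otimes_R N_{\alpha_k}$. This description commutes with the faithfully flat base change $R \to R'$, where $R'$ is the analogue of $R$ for $G'$. So does the formation of $\scO(\bX^\wedge)$. We are thus reduced to $G'$, where the claim is~\cite[Theorem~9.1]{br1}; see~\cite[\S 8.5]{br2}.
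\end{proof}

Since $\Wf$ acts faithfully on $R$, the $\Af$-action on a torsion-free module is determined by its bimodule structure. Hence $\kappa^* : \sfA_{\mathrm f} \to \sfB$ is monoidal on the objects which are free over $R$ on both sides.

\section{Construction of the equivalence}
\label{sec:equiv}

\subsection{Statement}

In this section we write $\sZ(V)$ and $\Xi$ also for their images in $\sfA$. We will prove the following result, which implies Theorems~\ref{thm:intro-1} and~\ref{thm:intro-2}.

\begin{thm}
\label{thm:main}
There is an $R$-linear equivalence of monoidal categories $F : \sfB \simto \sfA$ such that
\[
F(V \otimes \scO_\Delta) \cong \sZ(V), \quad F(\scO) \cong \Xi, \quad F(\scM_w) \cong R_w, \quad F(\scB_s) \cong \V\scT_s.
\]
The first isomorphism is monoidal in $V$, and identifies $F(\sm^{\mathrm{taut}})$ with $\sm$.
\end{thm}

\subsection{Regularity of monodromy}

Let $\mathsf{C} \subset \sfP^0_{\Iw,\Iw}$ be the full subcategory of subquotients of the objects $\sZ^0(V)=\sZ(V) \otimes_R \bk$. Regularity of monodromy is also a step in~\cite{brr}; we give a proof which applies to all $G$ and $\ell$.

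\begin{prop}
\label{prop:fiber}
There is an exact faithful functor $\phi$ from $\mathsf{C}$ to vector spaces such that, on free sheaves on $\bG^\wedge$, the functor $\phi \circ \sZ^0$ is isomorphic to the fiber at $\su$.
\end{prop}

\begin{proof}
The map $\Fl_G \to \Fl_{G'}$ is a universal homeomorphism onto a union of connected components, and the same holds for the families used to define central sheaves. So pullback identifies $\mathsf{C}$ with the category of subquotients of the central sheaves of $G'$ attached to $\Rep(\bG) \subset \Rep(\bG')$, compatibly with products and monodromy. We may therefore assume (A1).

We use a Tannakian lemma from~\cite{be-cells}, in the form of~\cite[Lemma~3.1]{brr}. It applies to an exact central functor from $\Rep(\bG)$ to a Hom-finite abelian monoidal category of finite length, with exact product and simple unit, whose objects are subquotients of objects in the image. It says that such a functor is equivalent to restriction to a closed subgroup scheme. We obtain an exact faithful monoidal functor $\phi$ with $\phi\sZ^0(V)=V$, and $\phi(\sm)$ is the action of some $u \in \bG(\bk)$. By Lemma~\ref{lem:coh}\eqref{it:coh-4}, $\phi \circ \sZ^0$ is the fiber at $u$. It remains to prove that $u$ is regular unipotent.

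Let $\hgt(\lambda)=\sum_{\alpha>0}\langle \lambda,\alpha^\vee \rangle$. Let $\sZ(V)_{\leq n}$ be the part of the Wakimoto filtration involving the $\scW_\lambda$ with $\hgt(\lambda) \leq n$. By (R4) it is a truncation for a semiorthogonal decomposition, hence an exact functor of $V$. Reducing modulo $\fm$ and applying $\phi$, we obtain an exact filtration $(V_{\leq n})$ of the forgetful functor. Since $\phi$ sends invertible objects to lines, $\dim V_{\leq n}=\sum_{\hgt(\lambda) \leq n}\dim V_\lambda$. By (R4) we have $V_{\leq n} \otimes V'_{\leq m} \subset (V \otimes V')_{\leq n+m}$, so this is a tensor filtration by a dimension count.

Such a filtration is defined by a cocharacter of $\bG$, see~\cite[\S IV.2.4]{sa}. The dimensions show that this cocharacter is conjugate to $\sum_{\alpha>0}\alpha^\vee$. After conjugating we may assume that $V_{\leq n}=\bigoplus_{\hgt(\lambda) \leq n}V_\lambda$. The element $u$ preserves the filtration and acts trivially on its subquotients, so it lies in the unipotent radical of $\bB$. By~\cite[\S 4.1]{hu}, we must show that its component along $-\alpha$ is nontrivial for each simple root $\alpha$.

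Suppose that it is trivial. Let $s=s_\alpha$, and let $V$ be the simple module whose highest weight $\varpi$ is a fundamental weight attached to $\alpha$. Its only weights of height at least $\hgt(\varpi)-2$ are $\varpi$ and $s\varpi$. Let $E$ be the corresponding quotient of $\sZ(V)$ in $\sfA$, an extension of $R_{\st(\varpi)}$ by $R_{\st(s\varpi)}$. By our assumption, $\sm$ acts trivially on $E/\fm E$.

Set $N=\V\scT_s$. Then $E \star N$ and $N \star E$ are the largest torsion-free quotients of $\sZ(V) \star N$ and $N \star \sZ(V)$ with labels in $\{e,s\}\st(\varpi)\{e,s\}$. Centrality therefore gives an isomorphism $E \star N \cong N \star E$ compatible with $\sm$. So $\sm$ acts trivially on
\[
E \star (N/\fm N) \cong N \star (E/\fm E),
\]
and on its quotient $R_{\st(\varpi)} \star (N/\fm N)$. By (R4), the left action of $e^\varpi$ on $N/\fm N$ is then trivial. But on $N \cong N_\alpha$ the left and right actions of $e^\varpi$ differ by $(0,e^{s\varpi}-e^\varpi)$. This is a unit multiple of $(0,1-e^\alpha)$, which is nonzero on $N/\fm N$. We have reached a contradiction.
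\end{proof}

\subsection{Extension of \texorpdfstring{$\sZ$}{Z} to coherent sheaves}

\begin{prop}
\label{prop:F0}
The functor $V \otimes \scO \mapsto \sZ(V)$ extends to an exact, faithful, $R_0$-linear and monoidal functor $F_0 : \sfK \to \sfA$.
\end{prop}

\begin{proof}
Let $C$ be a bounded above complex of free objects of $\sfK$. By (R5) and Lemma~\ref{lem:coh}\eqref{it:coh-1} we get a complex $\sZ(C)$ in $\sfA$, whose terms are finite free $R$-modules. By Proposition~\ref{prop:fiber}, $\sZ(C) \otimes_R \bk$ has cohomology in the same degrees as the fiber of $C$ at $\su$. If $C$ is acyclic then so is this fiber, and so is $\sZ(C)$ by Nakayama's lemma. We therefore obtain an $R_0$-linear triangulated functor $L\sZ : D^-\sfK \to D^-\sfA$. We claim that $L\sZ(M)$ is concentrated in degree $0$ for all $M$ in $\sfK$.

First let $M$ be a vector bundle on the regular unipotent class, which is smooth of codimension $r$. The derived fiber of $M$ at $\su$ lies in degrees $[-r,0]$. So, over $R$, $L\sZ(M)$ is quasi-isomorphic to a complex of finite free modules in these degrees. Its cohomology is killed by $\fm_0$, hence has finite length. Since $R$ has depth $r$, the acyclicity lemma of Peskine--Szpiro gives the claim. By d\'evissage it holds whenever $M$ is killed by a power of $\fm_0$.

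In general we use noetherian induction on the support of $M$. By the previous case we may divide $M$ by its $\fm_0$-power torsion. If the result is nonzero, some $y \in \fm_0$ acts injectively on it, and $M/yM$ has smaller support. For $i<0$, the quotient of $\mathsf{H}^i(L\sZ(M))$ by $y$ embeds in $\mathsf{H}^i(L\sZ(M/yM))=0$. The claim follows from Nakayama's lemma.

Thus $F_0=\mathsf{H}^0 \circ L\sZ$ is exact. It is monoidal by the extension principle of \S\ref{ss:notation}. Finally $\phi(F_0(M) \otimes_R \bk)$ is the fiber of $M$ at $\su$, so $F_0$ is faithful by Lemma~\ref{lem:coh}\eqref{it:coh-2}.
\end{proof}

\subsection{Definition of the functor}

By (c) in \S\ref{ss:reg-locus}, the algebra map $\scO \otimes_{R_0} R \to \scE$ is an isomorphism over the generic point of $\Spec(R_0)$. The algebra $F_0(\scE)$ is torsion-free by exactness, and its only label is $e$. It is therefore simply a finite $R$-subalgebra of $Q \otimes_{R_0} R$. As $R$ is normal, multiplication $Q \otimes_{R_0} R \to Q$ restricts to an algebra map $F_0(\scE) \to R_e$.

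Let $\scS=\pi_*\scO$. By (b) and Lemma~\ref{lem:finite} we have $\scS=\scE \otimes_R \Af$, where $R$ maps to $\Af$ by left monodromy. We obtain an algebra map $F_0(\scS) \to R_e \otimes_R \Af$. Through the action of $\Af$, it makes $\Xi$ a left $F_0(\scS)$-module. For $M$ in $\sfB$ we set
\[
F(M)=F_0(\pi_*M) \star_{F_0(\scS)} \Xi,
\]
the relative product being the usual coequalizer. This functor is $R$-linear and right exact. We have $F(\pi^*K) \cong F_0(K) \star \Xi$ for $K \in \sfK$, compatibly with the actions of $\Af$. By right exactness we deduce natural isomorphisms
\begin{equation}
\label{eqn:F-formula}
F(\pi^*K \otimes \kappa^*N) \cong F_0(K) \star N \qquad (K \in \sfK,\ N \in \sfA_{\mathrm f}).
\end{equation}

\begin{lem}
\label{lem:F}
The functor $F$ is monoidal, exact and faithful, and $F \otimes_R Q$ is fully faithful.
\end{lem}

\begin{proof}
Consider the sums of objects $V \otimes \kappa^*N$, with $N$ free over $R$ on both sides. They form a monoidal subcategory of $\sfB$ containing the free sheaves, on which $F$ takes torsion-free values. On these objects, \eqref{eqn:F-formula} and centrality give associative and unital isomorphisms
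\[
F(V \otimes \kappa^*N) \star F(V' \otimes \kappa^*N') \cong \sZ(V \otimes V') \star N \star N' \cong F\bigl((V \otimes \kappa^*N) \circledast (V' \otimes \kappa^*N')\bigr).
\]
By (R5) they are natural for the morphisms $f \otimes \kappa^*g$, where $f$ is a morphism of free sheaves on $\bG^\wedge$ and $g$ is a morphism in $\sfA_{\mathrm f}$. By (c), these morphisms span all morphism spaces after tensoring with $Q$. By torsion-freeness, our isomorphisms are then natural for all morphisms. The extension principle makes $F$ monoidal.

Now~\eqref{eqn:OMO} gives
\[
\Xi \star F(M) \star \Xi \cong F_0(\pi_*M) \star \Xi.
\]
The functors $F_0$ and $\pi_*$ are exact and faithful, as are the products with $\Xi$. Hence so is $F$.

In $F(V \otimes \scO)=\sZ(V) \star \Xi$, the label $\st(\lambda)x$ with $x \in \Wf$ has multiplicity $\dim V_\lambda$. By Lemma~\ref{lem:coh}\eqref{it:coh-3} and a dimension count, the faithful functor $F \otimes_R Q$ is full on free sheaves. Every object of $\sfB \otimes_R Q$ is a direct summand of a free one, so the last claim follows.
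\end{proof}

\subsection{Images of Soergel sheaves}

\begin{lem}
\label{lem:images}
We have $F(\scM_w) \cong R_w$ for $w \in W$, and $F(\scB_s) \cong \V\scT_s$ for $s \in S$.
\end{lem}

\begin{proof}
Being exact, $F$ preserves regular sequences, so it sends $R$-flat objects to $R$-free ones. For $w \in \Wf$ the first claim is a case of~\eqref{eqn:F-formula}.

The object $F(\scO_\Delta(\lambda))$ is $R$-free, and of rank one since $F \otimes_R Q$ is fully faithful. It is a subquotient of some $\sZ(V)$, so its label is a translation $\st(\mu)$. The tautological automorphism acts on $\scO_\Delta(\lambda)$ by $e^\lambda$, see~\cite[\S 2.5]{br2}. Hence $\mu=\lambda$ by (R4). Monoidality gives the first claim in general.

It follows that $F(\scB_s)$ is $R$-free of rank $2$, with labels $e$ and $s$. Multiplication by $(1-e^\beta,0)$ on $N_\beta$ is nonzero modulo $\fm$. This property is preserved by $\kappa^*$, by tensoring with a line bundle, and by $F$, since these functors are exact and faithful. So $F(\scB_s)$ is of type $s$, and we conclude by Lemma~\ref{lem:Ts}.
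\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to show that $F$ is full and essentially surjective.

First let $f : F(M) \to F(N)$ be a morphism, with $N$ torsion-free. By Lemma~\ref{lem:F} we have $cf=F(g)$ for some $g : M \to N$ and some nonzero $c \in R$. The composition $M \to N \to N/cN$ is killed by $F$, so it vanishes. Hence $g=cg'$ for some $g'$, and $f=F(g')$.

Next we show that $A_n$ lies in the essential image. By Lemma~\ref{lem:images} and monoidality, $\Lambda_n \cong F(M)$ for some $M$. Let $v=(v_1,\dots,v_k)$ be an $R$-basis of $\Lambda_n$, viewed as an element of $\Lambda_n^{\oplus k}$. Proposition~\ref{prop:stabilizer} says that
\[
A_n \cong A_n \cdot v=(Q^{W_n} \cdot v) \cap \Lambda_n^{\oplus k}.
\]
By semisimplicity, $Q^{W_n} \cdot v$ is the kernel of an $A$-linear endomorphism of $\Lambda_n^{\oplus k} \otimes_R Q$. After multiplying it by a nonzero element of $R$, we can write this endomorphism as $F(g)$ with $g \in \End(M^{\oplus k})$. Then $A_n \cong F(M_n)$, where $M_n=\ker(g)$. The object $M_n$ is torsion-free because $F$ is exact and faithful.

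Every object of $\sfA$ is the cokernel of a morphism between free $A_n$-modules, for some $n$. By the two previous paragraphs, $F$ is essentially surjective.

Finally, let $f : F(M) \to F(N)$ be arbitrary. Choose surjections $M' \to M$ and $N' \to N$ from free sheaves, and $n$ such that $F(M')$ and $F(N')$ are $A_n$-modules. A surjection $A_n^{\oplus d} \to F(M')$ comes from a surjection $M_n^{\oplus d} \to M'$, so we may replace $M'$ by $M_n^{\oplus d}$. Then $f$ lifts to a morphism $F(M') \to F(N')$, which is of the form $F(g)$. By faithfulness, $g$ descends to a morphism $M \to N$, whose image under $F$ is $f$.
\end{proof}

We set $\Phi=F^{-1} \circ \V : \sfP^\wedge \to \sfB$.

\begin{proof}[Proof of Theorems~\ref{thm:intro-1} and~\ref{thm:intro-2}]
Being monoidal and $R$-linear, $F$ respects both actions of $R$. Restricting it to the objects killed by a power of $\fm$, and then to those killed by $\fm$ on both sides, we obtain Theorem~\ref{thm:intro-1}.

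By Lemma~\ref{lem:ff}, $\Phi$ is fully faithful on $\sfT^\wedge$, and it is monoidal there. It sends $\scT_\omega$ to $\scM_\omega$ and $\scT_s$ to $\scB_s$. Since $\scT_w$ is a direct summand of $\scT_{\underline w}$, we obtain Theorem~\ref{thm:intro-2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
(1) The conjugation map $\bG \times \Sigma \to \bG_\reg$ is surjective by~\cite[\S 2.3]{br2}. It need not be smooth without (A2). But it is a morphism of smooth varieties whose fibers all have dimension $r$, so it is flat. By descent, restriction to $\Sigma$ gives a monoidal equivalence $\sfB \cong \Rep(\mathbb{I}^\wedge_\Sigma)$. The first two equivalences follow, and they are compatible by construction.

The generators of $\mathsf{SRep}(\mathbb{I}^\wedge_\Sigma)$ in~\cite[\S\S 3.2--3.3]{br2} correspond to the $\scM_\omega$, the $\scB_s$ with $s \in \Sf$, and objects $\scM_w \circledast \scB_{s'} \circledast \scM_{w^{-1}}$ where $s' \in \Sf$ and $ws'w^{-1}=s \in S \smallsetminus \Sf$. The image under $F$ of such an object is of type $s$, so the object is isomorphic to $\scB_s$. This gives the third equivalence.

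(2) We have $\tU_\reg=\bG/\rmZ_{\bB}(\su)$. By Theorem~\ref{thm:intro-1}, the subquotients of the objects $\sZ^0(V)$ are the sheaves supported scheme-theoretically on the diagonal of $\tU_\reg \times_{\bG} \tU_\reg$. They form the category $\Rep(\rmZ_{\bB}(\su))$, on which $\sZ^0$ is restriction. Every $\rmZ_{\bG}(\su)$-module is a subquotient of a $\bG$-module. So an equivalence as in the statement exists if and only if the diagonal is the whole fiber product, i.e.~if and only if $\rmZ_{\bG}(\su) \subset \bB$. By a theorem of Cotner~\cite{co}, this holds exactly when $\ell$ does not divide the order of $\pi_1(\mathscr{D}\bG)$. This group is the torsion subgroup of the quotient of $X^*(T)$ by the root lattice of $G$.
\end{proof}

\section{Some tilting perverse sheaves}
\label{sec:tilting}

\subsection{Statement}

From now on we assume (A1). Then $R_0$ is a power series ring, $R$ is free over it, and $\Af=R \otimes_{R_0} R$. The projection $\bY^\wedge \to \bG^\wedge$, again denoted $\pi$, is the base change of $\Spec(\Af) \to \Spec(R_0)$.

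For $V \in \Rep(\bG)$ we set $\scX_V=\sZ(V) \star \Xi \in \sfP^\wedge$. For $\lambda$ dominant, let $\mathrm{T}(\lambda)$ be the indecomposable tilting $\bG$-module of highest weight $\lambda$, and let $w_\lambda$ be the maximal element of $\Wf\st(\lambda)\Wf$.

\begin{prop}
\label{prop:tilting}
For any dominant $\lambda$ we have $\scX_{\mathrm{T}(\lambda)} \cong \scT_{w_\lambda}$.
\end{prop}

We will represent $\scX_{\mathrm{T}(\lambda)}$ by a minimal complex of tilting objects. Terms in degrees $i$ with $|i| \geq 2$ will be excluded using the affine Grassmannian, and terms in degrees $\pm1$ using Theorem~\ref{thm:main}.

\subsection{Morphisms and extensions}

The object $\scX_V$ is flat over $R$. For $y \notin \Omega$, the perverse sheaf $\sZ(V^*) \star L_y$ lies in $\ker\V$, so that
\[
\Hom(\scX_V,L_y)=\Hom(\Xi,\sZ(V^*) \star L_y)=0.
\]
Thus Lemma~\ref{lem:ff} applies with $M=\scX_V$. Since $\Phi(\scX_V)=V \otimes \scO$, we obtain
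\begin{equation}
\label{eqn:Hom-X}
\Hom(\scX_V,\scX_{V'})=\Hom_{\Coh^{\bG}(\bG)}(V \otimes \scO,V' \otimes \scO) \otimes_{\scO(\bT/\Wf)} \Af.
\end{equation}
For $f$ in this space, let $f(e) \in \Hom_{\bG}(V,V')$ be its fiber at the point $(e,e,e)$ of $\bY$.

\begin{lem}
\phantomsection
\label{lem:X}
\begin{enumerate}
\item
\label{it:X-1}
If $f(e)$ is split injective, resp.~split surjective, then so is $f$. In particular $\scX_V$ is indecomposable if $V$ is.
\item
\label{it:X-2}
If $V$ and $V'$ are tilting, then $\Ext^1(\scX_V,\scX_{V'})=0$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{it:X-1} Composing with a splitting, we may assume that $V=V'$ and that $f(e)$ is invertible. The determinant of $f$ is an invariant function on $\bY^\wedge$, i.e.~an element of the local ring $\Af$. It is a unit, so $f$ is invertible.

\eqref{it:X-2} By Lemma~\ref{lem:ff} this group embeds in $\Ext^1_{\sfB}(V \otimes \scO,V' \otimes \scO)$. The irregular locus of $\bG$ has codimension at least $3$. By flat base change we therefore have $\mathsf{H}^0(\St^\wedge_\reg,\scO)=\scO(\bY^\wedge)$ and $\mathsf{H}^1(\St^\wedge_\reg,\scO)=0$. So the latter group is
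\[
\mathsf{H}^1(\bG,V^* \otimes V' \otimes \scO(\bG)) \otimes_{\scO(\bT/\Wf)} \Af,
\]
which vanishes by Lemma~\ref{lem:vanishing}.
\end{proof}

\subsection{A functor to representations}

\begin{lem}
\label{lem:Theta}
There is a triangulated functor $\Theta : \sfD^\wedge \to \Db\Rep(\bG)$ with the following properties.
\begin{enumerate}
\item It sends the objects of $\sfT^\wedge$, and the $\scX_V$ with $V$ tilting, to tilting modules.
\item A morphism $f : \scX_V \to \scX_{V'}$ is split injective, resp.~split surjective, as soon as $\Theta(f)$ is.
\end{enumerate}
\end{lem}

\begin{proof}
By (A1) there is a weight $\varsigma$ which pairs to $1$ with all simple coroots. The closure of the orbit $\Gr^\varsigma_G$ in the affine Grassmannian supports a unique simple Iwahori--Whittaker perverse sheaf. By~\cite[Theorem~3.9]{bgmrr}, convolving it with the Satake category gives an equivalence of highest weight categories between $\Rep(\bG)$ and Iwahori--Whittaker perverse sheaves on $\Gr_G$, for any $\ell$. We use this to identify the Iwahori--Whittaker derived category with $\Db\Rep(\bG)$.

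Let $q_\dag$ be the $!$-pushforward along $\tFl_G \to \Gr_G$, shifted by $r$. It sends $\Delta_w$ to a standard object shifted by $[-n]$, and $\nabla_w$ to a costandard object shifted by $[n]$, for some $n \geq 0$. Hence it preserves tilting objects. So does Iwahori--Whittaker averaging $\Av$, which sends a (co)standard object to a (co)standard object if it is attached to a regular spherical orbit, and to $0$ otherwise; see~\cite[\S 3]{ar}. Choose $y$, minimal in $y\Wf$, such that $\tFl_{G,y}$ maps into $\Gr_G^\varsigma$. We set
\[
\Theta(M)=\Av\, q_\dag(M \star \scT_y).
\]
This functor sends $\sfT^\wedge$ to tilting modules.

The object $\Theta(\Xi)$ is supported on the closure of $\Gr_G^\varsigma$. It is an iterated extension of the objects $\Theta(\Delta_x) \cong \Theta(\delta) \neq 0$ for $x \in \Wf$. So it is a nonzero trivial $\bG$-module $N$, on which $\Af=\End(\Xi)$ acts.

By~\cite{ga}, $q_\dag\sZ(V)$ is the Satake sheaf of $V$. Monodromy acts trivially on it, since it is given by nearby cycles in a constant family. Moving $\sZ(V)$ to the right by centrality, we find that $\Theta(\scX_V) \cong N \otimes V$. This proves (1).

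Write $f=\sum f_i \otimes a_i$ as in~\eqref{eqn:Hom-X}. By (R5) and Lemma~\ref{lem:coh}\eqref{it:coh-4} we have $\Theta(f)=\sum a_i \otimes f_i(e)$. Let $N_1 \subset N$ be an $\Af$-stable line. Then $\Theta(f)$ maps the direct summand $N_1 \otimes V$ to $N_1 \otimes V'$ by $f(e)$. So if $\Theta(f)$ is split injective then so is $f(e)$, and so is $f$ by Lemma~\ref{lem:X}\eqref{it:X-1}. For surjections one uses a one-dimensional quotient of $N$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tilting}}
\label{ss:proof-tilting}

We have $\Hom(\Xi,L_x[i])=0$ for all $i$ and all $x \in \Wf \smallsetminus \{e\}$. By adjunction, $\Xi$ is killed by $!$-averaging, on either side, with respect to the parabolic subgroup attached to any $s \in \Sf$. Hence, for $s \in \Sf$,
\begin{equation}
\label{eqn:Xi-kills}
\Xi \star L_w=0 \ \text{ if } sw<w, \qquad L_w \star \Xi=0 \ \text{ if } ws<w.
\end{equation}

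Write $M^\sharp=\Xi \star M \star \Xi$. Let $\sfT^\sharp \subset \sfT^\wedge$ consist of the direct summands of the objects $\scT^\sharp$ with $\scT$ tilting. If $\scT_w \in \sfT^\sharp$, then $L_s \star \scT_w=0=\scT_w \star L_s$ for all $s \in \Sf$. Looking at the strata labeled $sw$ and $ws$, we see that $w$ is maximal in its double coset. Note also that $\Xi \star \Xi$ is a direct sum of copies of $\Xi$, by~\eqref{eqn:OMO} and Theorem~\ref{thm:intro-2}. So $\scX_V$ is a direct summand of $\scX_V^\sharp$.

We argue by induction on $\lambda$. Let $\scX=\scX_{\mathrm{T}(\lambda)}$, and let $C$ be the minimal complex over $\sfT^\wedge$ which represents it. Its terms lie in $\sfT^\sharp$. Since $\scX$ is supported on the closure of $\tFl_{G,w_\lambda}$, they are sums of objects $\scT_{w_\mu}$ with $\mu \preceq \lambda$. The restriction of $\scX$ to $\tFl_{G,w_\lambda}$ is a free $R$-module, which is nonzero since $w_\lambda$ is a label of $\V\scX$. By minimality, $\scT_{w_\lambda}$ occurs in $C^0$ and in no other term. By induction, each $C^i$ with $i \neq 0$ is then of the form $\scX_V$ with $V$ tilting.

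Suppose that the lowest nonzero term of $C$ is $C^{-a}$ with $a>0$. Let $d : C^{-a} \to C^{-a+1}$ be the differential, and consider the triangle given by stupid truncation:
\[
C^{>-a} \to \scX \xrightarrow{\xi} C^{-a}[a] \xrightarrow{\partial} C^{>-a}[1].
\]
If $a=1$, then $\xi=0$ by Lemma~\ref{lem:X}\eqref{it:X-2}. A null-homotopy of $\xi$ is a retraction of $d$, which contradicts minimality.

If $a \geq 2$, then $\Theta(\xi)=0$, because there are no higher extensions between tilting modules. So $\Theta(\partial)$ has a retraction. For the same reason this retraction factors through $\Theta(C^{-a+1})[a]$, so that $\Theta(d)$ is split injective. By Lemma~\ref{lem:Theta}, $d$ is split injective, which again contradicts minimality.

The dual argument, with split surjections, shows that $C$ has no term in positive degree. So $\scX \cong C^0$. This object contains $\scT_{w_\lambda}$ as a direct summand, and it is indecomposable by Lemma~\ref{lem:X}\eqref{it:X-1}. \qed

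\section{Perverse coherent sheaves}
\label{sec:pcoh}

We continue to assume (A1).

\subsection{The t-structure}
\label{ss:pcoh}

In every characteristic, $\cU$ consists of finitely many classes, and the fiber of $\tU \to \cU$ over a class of codimension $c$ in $\cU$ has dimension $c/2$; see~\cite[Chaps.~3 and~6]{hu}. In particular $c$ is even. The theory of Arinkin--Bezrukavnikov~\cite[\S\S 3--4]{arb} therefore applies to the infinitesimal neighborhoods of $\cU$ in $\bG$ or in $\bY$, and gives the \emph{perverse coherent} t-structures on $\Db\Coh_0^{\bG}(\bG)$ and $\Db\Coh_0^{\bG}(\bY)$.

A complex $M$ on $\bG$ is nonpositive if each $\mathscr{H}^i(M)$ is supported in codimension at least $2i$ in $\cU$. It is nonnegative if its dual $R\mathscr{H}om(M,\scO_{\bG})[r]$ is nonpositive. On $\bY$ these conditions are tested after pushforward to $\bG$. The simple objects of the heart are the intermediate extensions of the simple equivariant vector bundles on unipotent classes.

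By the dimension formula and Grothendieck duality, the derived direct image of any equivariant line bundle on $\tU$ is perverse. By the Artin--Rees lemma, $\Db\Coh_0^{\bG}(\bY)$ is the full subcategory of $\Db\Coh^{\bG}(\bY^\wedge)$ of complexes with cohomology supported on $\cU$.

\subsection{Definition of the functor}

For $\scT$ in $\sfT^\wedge$, let $\Psi(\scT)$ be the equivariant $\scO(\bY^\wedge)$-module $\Gamma(\St^\wedge_\reg,\Phi(\scT))$. By Section~\ref{sec:tilting}, the objects of $\sfT^\sharp$ are exactly the $\scX_V$ with $V$ tilting, and $\Psi(\scX_V)=V \otimes \scO_{\bY^\wedge}$. By~\eqref{eqn:OMO} we have $\pi^*\pi_*\Psi(\scT) \cong \Psi(\scT^\sharp)$. Hence $\pi_*\Psi(\scT)$ is a direct summand of $V \otimes \scO_{\bG^\wedge}$ for some tilting module $V$. In particular $\Psi(\scT)$ is coherent, and we obtain a triangulated functor
\[
\Psi : \sfD^\wedge \cong \Kb\sfT^\wedge \to \Db\Coh^{\bG}(\bY^\wedge).
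\]
It is $R_0$-linear on $\sfP^\wedge$. Since $\Phi$ is exact, for $M$ perverse the restriction of $\Psi(M)$ to the regular locus is $\Phi(M)$.

\begin{lem}
\label{lem:Psi-Hom}
For $M \in \Kb\sfT^\sharp$ and $N \in \sfD^\wedge$ we have $\Hom(M,N) \simto \Hom(\Psi M,\Psi N)$.
\end{lem}

\begin{proof}
We may assume that $M=\scX_V$ with $V$ tilting, and that $N=\scT[i]$ with $\scT$ tilting. The right-hand side is then $\mathsf{H}^i(\bG,V^* \otimes \Psi(\scT))$. For $i \neq 0$ both sides vanish, the right one by Lemma~\ref{lem:vanishing}. For $i=0$ the claim is the full faithfulness of $\Phi$ on $\sfT^\wedge$.
\end{proof}

Tilting modules generate $\Db\Rep(\bG)$. So a bounded complex of $\bG$-modules is acyclic if it is killed by $R\Hom_{\bG}(V,-)$ for all tilting $V$. If $w \notin \fWf$, then~\eqref{eqn:Xi-kills} and the self-duality of $\Xi$ give
\begin{equation}
\label{eqn:orthogonal}
\Hom(M^\sharp,L_w[i])=0 \quad \text{for all $M$ and $i$.}
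\end{equation}
With Lemma~\ref{lem:Psi-Hom}, this shows that $\Psi(L_w)=0$. Hence $\Psi$ induces a functor $\fDf \to \Db\Coh_0^{\bG}(\bY)$, which we denote in the same way.

\subsection{Images of standard and costandard objects}

\begin{lem}
\label{lem:Psi-Wak}
For $\lambda$ dominant we have $\pi_*\Psi(\nabla_{\st(\lambda)}) \cong R\nu_*\scO_{\tG^\wedge}(\lambda)$. The complex $\pi_*\Psi(\Delta_{\st(-\lambda)})$ is the image of this one under $R\mathscr{H}om(-,\scO_{\bG^\wedge})$.
\end{lem}

\begin{proof}
Write $\nabla=\nabla_{\st(\lambda)}$. Since $\Hom(\scT,\nabla[i])=0$ for $\scT$ tilting and $i>0$, the minimal complex representing $\nabla$ lies in nonpositive degrees. So does $\Psi(\nabla)$, whose restriction to the regular locus is $\scO_\Delta(\lambda)$ by Theorem~\ref{thm:main}. We deduce morphisms of complexes of equivariant $\scO(\bG^\wedge)$-modules
\[
\pi_*\Psi(\nabla) \to \Gamma(\tG^\wedge_\reg,\scO(\lambda))=\Gamma(\tG^\wedge,\scO(\lambda)) \to R\Gamma(\tG^\wedge,\scO(\lambda)).
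\]
Apply $R\Hom_{\bG}(V,-)$ with $V$ tilting. By Lemma~\ref{lem:Psi-Hom}, the left-hand side gives $\Hom(\scX_V,\nabla)$ in degree $0$. The right-hand side gives
\[
\mathsf{H}^\bullet(\bB,V^* \otimes \bk_{\bB}(\lambda) \otimes \scO(\bB)) \otimes_{\scO(\bT)} R.
\]
By Lemma~\ref{lem:vanishing} this is concentrated in degree $0$, where it is $\Hom_{\sfB}(V \otimes \scO,\scO_\Delta(\lambda))$. The map between the two is induced by $\Phi$, and is bijective by Lemma~\ref{lem:ff}. This proves the first claim.

The bimodules $\Phi(\scT)$ are locally free over $\scE$ on both sides, hence have duals in $\sfB$. Dualizing the exact sequences in the proof of Lemma~\ref{lem:Ts}, we see that the dual of $\V\scT_s$ is again of type $s$. So every object $\scT$ of $\sfT^\wedge$ has a dual $\scT^\vee$ in $\sfT^\wedge$, with $\Phi(\scT^\vee)=\mathscr{H}om_{\scE}(\Phi(\scT),\scE)$.

As $R$ and $R_0$ are regular, we have $\Hom_{R_0}(R,R_0) \cong R$. Hence $\pi_*\Phi(\scT^\vee)$ is naturally the $\scO$-linear dual of $\pi_*\Phi(\scT)$. This isomorphism extends from the regular locus, and identifies $\pi_*\Psi(\scT^\vee)$ with the vector bundle dual to $\pi_*\Psi(\scT)$. Duals in $\Kb\sfT^\wedge$ are computed termwise, and the dual of the invertible object $\nabla_{\st(\lambda)}$ is its inverse $\Delta_{\st(-\lambda)}$. The second claim follows.
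\end{proof}

Let $M$ be the pullback of an $\Iw$-equivariant complex on $\Fl_G$, and let $s \in \Sf$. Then $\Delta_s \star M$ and $\nabla_s \star M$ are again of this form. Each is related to $M$ by a morphism whose cone is equivariant for the parahoric subgroup attached to $s$, hence vanishes in $\fDf$. The same holds on the right. So for $x,y \in \Wf$ we have
\begin{equation}
\label{eqn:quotient-iso}
\Delta_x \star M \star \Delta_y \cong M \cong \nabla_x \star M \star \nabla_y \quad \text{in $\fDf$.}
\end{equation}

\begin{prop}
\label{prop:t-exact}
The functor $\Psi : \fDf \to \Db\Coh_0^{\bG}(\bY)$ is t-exact.
\end{prop}

\begin{proof}
Let $\lambda$ be dominant, and let $y_1,\dots,y_r$ be a regular system of parameters of $R_0$. Taking successive cones of the $y_i$ in Lemma~\ref{lem:Psi-Wak}, we find
\[
\pi_*\Psi(\nabla_{\st(\lambda)} \otimes_{R_0} \bk) \cong R\nu_*\bigl(\scO_{\tG^\wedge}(\lambda) \otimes_{R_0} \bk\bigr).
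\]
This is an iterated extension of copies of $R\nu_*\scO_{\tU}(\lambda)$, so it is perverse. In the same way $\pi_*\Psi(\Delta_{\st(-\lambda)} \otimes_{R_0} \bk)$ is its dual in the sense of \S\ref{ss:pcoh}, so it is perverse too.

These two complexes are iterated self-extensions of $\pi_*\Psi(\overline\nabla_{\st(\lambda)})$ and $\pi_*\Psi(\overline\Delta_{\st(-\lambda)})$ respectively. Considering the highest and lowest perverse cohomology objects, we see that the latter complexes are perverse. Every double coset in $\Wf \backslash W/\Wf$ contains a dominant and an antidominant translation. So by~\eqref{eqn:quotient-iso}, $\Psi(\overline\Delta_w)$ and $\Psi(\overline\nabla_w)$ are perverse for all $w$.

Finally, any object of $\sfP_{\Iwu,\Iwu}$ is an iterated extension of objects $\overline\Delta_w[i]$ with $i \geq 0$, and also of objects $\overline\nabla_w[i]$ with $i \leq 0$. Its image is therefore perverse.
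\end{proof}

\subsection{Fully faithfulness}

\begin{prop}
\label{prop:Psi-ff}
The functor $\Psi$ is fully faithful on $\fDf$.
\end{prop}

\begin{proof}
For $M \in \sfP_{\Iwu,\Iwu}$, the surjection $\Xi \to \delta$ induces a morphism of perverse sheaves $M^\sharp \to M$. We claim that it is surjective in the heart of $\fDf$. The kernel of $\Xi \to \delta$ has a standard filtration. So if $M$ is simple, \eqref{eqn:quotient-iso} shows that the cone of $M^\sharp \to M$ is an iterated extension of copies of $M[1]$ in $\fDf$. The general case follows by induction on the length, since $(-)^\sharp$ is exact.

For $M,N$ in the heart of $\fDf$, consider the map
\[
\psi^i_{M,N} : \Hom_{\fDf}(M,N[i]) \to \Hom(\Psi M,\Psi N[i]).
\]
By~\eqref{eqn:orthogonal}, morphisms from $M^\sharp$ are the same in $\fDf$ and in $\sfD^\wedge$. As $M^\sharp \in \Kb\sfT^\sharp$, Lemma~\ref{lem:Psi-Hom} shows that $\psi^i_{M^\sharp,N}$ is bijective for all $i$.

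We prove by induction on $i$ that $\psi^i_{M,N}$ is bijective for all $M$ and $N$. For $i<0$ both sides vanish, by Proposition~\ref{prop:t-exact}. For the induction step, compare the long exact sequences attached to $0 \to M' \to M^\sharp \to M \to 0$. The four-lemma first shows that $\psi^i_{M,N}$ is injective for all $M$. Applying this to $M'$, the five-lemma then shows that $\psi^i_{M,N}$ is bijective. Since the t-structure is bounded, the proposition follows.
\end{proof}

\subsection{Essential surjectivity}

\begin{proof}[Proof of Theorem~\ref{thm:intro-3} and Corollary~\ref{cor:LV}]
By Propositions~\ref{prop:t-exact} and~\ref{prop:Psi-ff}, the essential image of $\Psi$ is a full triangulated subcategory which is stable under perverse truncation. For $n \geq 1$, let $\scO_n$ be the quotient of $\scO_{\bY^\wedge}$ by $(y_1^n,\dots,y_r^n)$. If $V$ is tilting, then $V \otimes \scO_n$ is the image of the corresponding quotient of $\scX_V$. Since tilting modules generate $\Db\Rep(\bG)$, the essential image contains $V \otimes \scO_n$ for all $V$.

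Every object of $\Coh_0^{\bG}(\bY)$ is a quotient of such a sheaf. So a perverse coherent sheaf $M$ is represented by a bounded above complex whose terms are of this form. A sufficiently long stupid truncation $M'$ of this complex lies in the essential image, and the cone of $M' \to M$ is a sheaf placed in degree at most $-2$. Then $M$ is the degree-$0$ perverse cohomology of $M'$, so it lies in the essential image. This proves Theorem~\ref{thm:intro-3}.

The simple objects of the heart of $\fDf$ are the $L_w$ with $w \in \fWf$. Comparing with the description of simple perverse coherent sheaves in \S\ref{ss:pcoh}, we obtain Corollary~\ref{cor:LV}.
\end{proof}

\end{document}
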